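\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,fullpage,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newenvironment{pf}{\noindent\underline{Proof}:}{\hfill$\blacksquare$\medskip}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\bn}{\bar{\mathsf{n}}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sw}{\mathsf{w}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}

\title{The Jacquet--Rallis fundamental lemma\\ for arbitrary quadratic extensions}
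\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Lie algebra version of the Jacquet--Rallis fundamental lemma to every separable quadratic extension of non-Archimedean local fields, with no condition on the ramification or on the characteristic. The unit function on the linear side is replaced by a multiple of the characteristic function of one explicit coset of a lattice. The result covers all modular Hermitian lattices. For tamely ramified extensions we also treat all vertex lattices. The proofs are local and elementary.
\end{abstract}

\tableofcontents

\section{The fundamental lemma at ramified places: statement of the main results}

Let $E/F$ be a separable quadratic extension of non-Archimedean local fields of any characteristic. We write $x\mapsto\bar x$ for its nontrivial automorphism, $\cO$ and $\cO_E$ for the rings of integers, $\fp$ for the maximal ideal of $\cO$, and $q=|\cO/\fp|$. Let $\eta$ be the quadratic character of $F^\times$ attached to $E$ and let $\fp^c$ be its conductor. Thus $c=0$, $c=1$ or $c\geqslant2$ according as $E/F$ is unramified, tamely ramified or wildly ramified. We choose uniformizers $\pi$ of $E$ and $\varpi$ of $F$, with $\varpi=\pi$ if $c=0$ and $\varpi=\pi\bar\pi$ otherwise. The different of $E/F$ is $\pi^c\cO_E$. Let $n\geqslant1$, and put
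$$m=\lfloor n/2\rfloor,\qquad r=n-m.$$

The letter $W$ denotes one of the two nondegenerate Hermitian spaces of dimension $n$, and $h$ its form, linear in the first variable. Let $\fh_W$ be the space of self-adjoint operators on the orthogonal sum $W\oplus E$. The groups $\GL_n(F)$ and $\rU(W)$ act by conjugation on $\gl_{n+1}(F)$ and $\fh_W$. We write elements of either space as
$$Y=\begin{pmatrix}X&v\\ v^*&\lambda\end{pmatrix},\qquad \lambda\in F,$$
where $v^*=h(\cdot,v)$ in the Hermitian case. The invariants of $Y$ are $\lambda$, the characteristic polynomial $P$ of $X$, and the linear form $\ell(a)=v^*av$ on $F[X]$. We call $Y$ \emph{regular} if $\Delta=\det(\ell(X^{i+j}))_{0\leqslant i,j<n}$ is nonzero. Two regular elements \emph{match} if they have the same invariants. A regular $Y\in\gl_{n+1}(F)$ matches exactly one unitary orbit, which lies in the space $\fh_W$ with $\eta(\det W)=\eta(\Delta)$.

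For regular elements $Y\in\gl_{n+1}(F)$ and $Y_W\in\fh_W$ we put $\omega(Y)=\eta(\det(v^*,v^*X,\ldots,v^*X^{n-1}))$ and
$$O(Y,f')=\int_{\GL_n(F)}f'(g^{-1}Yg)\,\omega(g^{-1}Yg)\,dg,\qquad O(Y_W,f_W)=\int_{\rU(W)}f_W(g^{-1}Y_Wg)\,dg,$$
where $\vol(\GL_n(\cO))=1$. A function $f'\in C_c^\infty(\gl_{n+1}(F))$ \emph{matches} a pair $(f_W)_W$, $f_W\in C_c^\infty(\fh_W)$, if these two integrals agree whenever $Y$ and $Y_W$ match.

For a lattice $\Lambda\subset W$, let $\Lambda^\#=\{x\mid h(x,\Lambda)\subset\cO_E\}$, let $\rU(\Lambda)$ be its stabilizer, and let
$$\fh_\Lambda=\{Y\in\fh_W\mid X\Lambda^\#\subset\Lambda,\ v\in\Lambda,\ \lambda\in\cO\}.$$
For the standard lattice $\cO_E^n$, this is the set of integral Hermitian matrices. We say that $\Lambda$ is an \emph{$s$-lattice} if $\Lambda^\#=\pi^s\Lambda$ and $h(x,x)\in\cO$ for all $x\in\Lambda$. The $0$-lattices are the self-dual lattices. We always assume that
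$$0\leqslant s\leqslant c,\qquad s=0\ \text{ if $n$ is odd.}$$
There are no $s$-lattices for the other values $s\geqslant 0$, because $\Tr_{E/F}h(\Lambda,\Lambda)\subset\cO$ and because $\pi^sh$ is alternating modulo $\pi$ when $s\geqslant1$. Every modular lattice is a multiple of an $s$-lattice on which $h(x,x)$ represents a unit. We set
$$f_{W,s}=\sum_{\Lambda}\vol(\rU(\Lambda))^{-1}\one_{\fh_\Lambda},$$
where $\Lambda$ runs over representatives of the finitely many $\rU(W)$-orbits of $s$-lattices.

On the linear side, let $E_{i,j}$ be the elementary matrices and put
$$\xi=\sum_{j=1}^rE_{2r+1-j,\,j},\qquad \mathfrak{k}(e)=\{Y\in\gl_{n+1}(\cO)\mid Y_{ij}\in\fp^e\text{ for }j\leqslant r<i\}.$$
Let $b_n$ be the number of split injections $(\cO/\fp^c)^r\to(\cO/\fp^c)^n$. It equals $1$ if $c=0$ and $q^{cnr}\prod_{i=m+1}^n(1-q^{-i})$ otherwise. We set
$$f'_s=\eta(-1)^m\,b_n\,q^{-(c-s)r(r-1)/2}\;\one_{\varpi^{-s}\xi+\mathfrak{k}(c-s)}.$$
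For instance, if $n=2$ and $s=0$, the coset consists of the integral $3\times3$ matrices with $Y_{21}\equiv1$ and $Y_{31}\equiv0$ modulo $\fp^c$.

\begin{theo}\label{T1}
For every $E/F$ and all $n$ and $s$ as above, $f'_s$ matches $(f_{W,s})_W$.
\end{theo}

If $c=0$, then $f'_0=\one_{\gl_{n+1}(\cO)}$ and we recover the usual fundamental lemma \cite[Theorem 1]{BP}, whose $n$ is our $n+1$.

The isometry classes of lattices are easily separated. Write ${}^tf'(Y)=f'({}^tY)$. The matrices $Y$ and ${}^tY$ have the same invariants and $\omega(Y)\omega({}^tY)=\eta(\Delta)$, so
\begin{equation}\label{transp}
O(Y,{}^tf')=\eta(\Delta)\,O(Y,f').
\end{equation}
Next, if $c\geqslant 1$, the $s$-lattices that do not represent a unit are the lattices $\pi\Lambda$ with $\Lambda$ an $(s+2)$-lattice. Finally, if $\operatorname{char}F\neq2$, modular lattices in a given space are classified by their scale and norm ideals \cite[\S\S7, 8, 10]{Jac}. Theorem \ref{T1} therefore has the following consequence, which applies in particular to the set of integral Hermitian matrices.

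\begin{cor}
Assume that $\operatorname{char}F\neq2$. Let $\Lambda\subset W$ be an $s$-lattice representing a unit, and normalize $\vol(\rU(\Lambda))=1$. Put
$$g'(X,v,v^*,\lambda)=f'_s(X,v,v^*,\lambda)-f'_{s+2}(\varpi^{-1}X,\varpi^{-1}v,v^*,\lambda),$$
the second term being omitted if $n$ is odd or $s+2>c$. Then $\frac12(g'+\eta(\det W)\,{}^tg')$ matches the pair formed by $\one_{\fh_\Lambda}$ and by the zero function for the other Hermitian space.
\end{cor}

For the second theorem, suppose that $c=1$ and let $0\leqslant k\leqslant m$. A \emph{vertex lattice of type $k$} is a lattice with $\pi\Lambda\subset\Lambda^\#\subset\Lambda$ and $[\Lambda:\Lambda^\#]=q^{2k}$. Put
$$\mathfrak{u}_\Lambda=\{Y\in\fh_W\mid \pi X\Lambda\subset\Lambda,\ v\in\Lambda^\#,\ \lambda\in\cO\},\qquad \phi_{W,k}=\sum_\Lambda\vol(\rU(\Lambda))^{-1}\one_{\mathfrak{u}_\Lambda},$$
the sum being over the orbits of such lattices. If $\bar\pi=-\pi$, the map $(X,v,\lambda)\mapsto\pi\cdot(X,\pi^{-1}v,\lambda)$ identifies $\mathfrak{u}_\Lambda$ with the Lie algebra of the stabilizer of $\Lambda\oplus\cO_E$ in $\rU(W\oplus E)$.

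A \emph{chain of type $k$} is an increasing sequence $(L_i)_{i\in\mathbb{Z}}$ of lattices in $F^n$ such that $L_{i+4}=\varpi^{-1}L_i$ and the quotients $G_i=L_i/L_{i-1}$ have dimensions $r-k,\,k,\,m-k,\,k$ for $i=0,1,2,3$. The chain is \emph{adapted} to $(X,v,v^*)$ if
$$XL_i\subset L_{i+2}\ \ (i\in\mathbb{Z}),\qquad v\in L_0,\qquad v^*L_3\subset\cO,$$
and if the following condition holds. The condition comes with a sign $\epsilon$.
\begin{itemize}
\item For $n$ even, $X:G_2\to G_4$ and $X:G_3\to G_5$ are bijective. Lift bases of $G_2$ and $G_3$ to vectors $x_1,\ldots,x_m$ and put $\epsilon=\eta(\det(Xx_1,x_1,\ldots,Xx_m,x_m))$.
\item For $n$ odd, $(v^*,X):G_0\to\cO/\fp\oplus G_2$ and $X:G_1\to G_3$ are bijective. Take $x_0\in L_0$ with $v^*x_0=1$, lift bases of $\ker(v^*|G_0)$ and $G_1$ to $x_1,\ldots,x_m$, and put $\epsilon=\eta(\det(x_0,Xx_1,x_1,\ldots,Xx_m,x_m))$.
\end{itemize}
Other choices multiply these determinants by squares, so $\epsilon$ is well defined. Fix a chain of type $k$, with stabilizer $K\subset\GL_n(F)$. Let $\phi'_k(Y)=\vol(K)^{-1}\epsilon$ if this chain is adapted to $(X,v,v^*)$ and $\lambda\in\cO$, and let $\phi'_k(Y)=0$ otherwise.

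\begin{theo}\label{T2}
If $c=1$, then $\phi'_k$ matches $(\phi_{W,k})_W$ for all $n$ and $k$.
\end{theo}

The unramified case of Theorem \ref{T1} was conjectured in \cite{JR}. Yun \cite{Yu} proved it in characteristic greater than $n+1$, and Gordon's appendix to his paper treats $p$-adic fields with $p$ large. Beuzart-Plessis \cite{BP} proved it for all $p$-adic fields. See also \cite{Zha2} for a global approach, and \cite{BI} for the passage to small positive characteristic through close fields. Still for unramified $E/F$, the lemma has been extended to spherical Hecke algebras \cite{Le,WZ} and to maximal parahoric levels \cite{ZZ,LRZ}.

For ramified extensions of $p$-adic fields, transfers exist by W. Zhang's theorem \cite{Zha1}, but its proof gives no formula. In the group setting, Rapoport, Smithling and Zhang \cite[Introduction]{RSZ} point out that the unit function then has zero orbital integrals and that there is no natural candidate to replace it. The ramified arithmetic transfer conjectures of \cite{RSZ,LuRZ} are accordingly stated with unspecified test functions. We know of no earlier explicit transfer of these lattice functions in arbitrary rank, even for tame extensions. We treat only the Lie algebra version here, and for wild extensions only modular lattices.

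The plan of the proof, an induction on $n$ combined with a Weil representation on orbital integrals, is that of \cite{BP}. In characteristic zero, the compatibilities with Fourier transforms in Section \ref{Sweil} are due to W. Zhang \cite[Theorem 4.17]{Zha1}. We include proofs in order to cover all characteristics. The joint use of $\Lambda$ and $\Lambda^\#$ in Section \ref{Svertex} is parallel to the double induction of Z. Zhang \cite{ZZ}. In the ramified case, the elements of $\SL_2(F)$ provided by the induction usually generate only a compact subgroup, so the final step of \cite{BP} does not apply. We replace it by the arguments of Sections \ref{Svan} and \ref{Send}, which compare the action of the larger group $\SL_2(F[X])$ with the symmetry $X\mapsto X+tvv^*$.

\section{Induction and first cases of Theorem \ref{T1}}\label{Sind}

All our test functions depend on $\lambda$ through the factor $\one_\cO(\lambda)$. We drop this variable and work with triples $(X,v,v^*)$. Let $\cA_n\subset F^{2n}$ be the open set of pairs $(P,\ell)$ with $\Delta\neq0$, and write $A=F[z]/(P)=F[X]$. A point of $\cA_n$ is represented on the two sides by
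$$V=A,\quad v=1,\quad v^*=\ell\qquad\text{and}\qquad W=A\otimes_FE,\quad h(x,y)=\ell(x\bar y),\quad v=1.$$
The regular triples form locally trivial principal bundles over their images in $\cA_n$, so orbital integrals are locally constant functions on $\cA_n$. The points with $P$ separable are dense, and so are those with $\ell(1)\neq0$.

For $u\in A^\times$ we write $\det u$ for its norm and $u\ell=\ell(u\,\cdot)$. We put
$$\Omega=v^*\wedge v^*X\wedge\cdots\wedge v^*X^{n-1},\qquad S_t(X,v,v^*)=(X+tvv^*,v,v^*)\quad(t\in F).$$
The map $S_t$ commutes with the group actions and preserves $\Omega$, hence $\omega$. It descends to $\cA_n$.

In the rest of this section $c\geqslant1$, so that $\eta(\varpi)=1$. Let $I'$ and $I$ be the functions on $\cA_n$ given by the orbital integrals of $f'_s$ and of $(f_{W,s})_W$. We prove that $I'=I$ by induction on $n$, starting from $n=0$, where both equal $1$. Put
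$$T=\varpi^sX,\qquad Z=\varpi^sX^2,\qquad R=\cO[T,Z]\subset A,$$
and note that $T^2=\varpi^sZ$.

\subsection{A character sum}

Let $\cO_c=\cO/\fp^c$ and let $\chi$ be the function on $\cO_c$ equal to $\eta$ on units and to $0$ elsewhere. As $\eta$ has conductor $\fp^c$, the sum of $\chi$ over a coset of a nonzero ideal is zero.

Let $M$ be a free $\cO_c$-module of rank $n$ with a volume form $\Omega_M$, an endomorphism $T$ and a linear form $\theta$. For $n=2m$ we set
$$\Sigma(M,T,\theta)=|\GL_r(\cO_c)|^{-1}\sum_{x\in(\ker\theta)^m}\chi\big(\Omega_M(Tx_1,x_1,\ldots,Tx_m,x_m)\big).$$
For $n=2m+1$, give $\tilde M=\cO_c\oplus M$ the volume form with $\tilde\Omega(1,\cdot)=\Omega_M$, put $\tilde Tx=(\theta(x),Tx)$, and set
$$\Sigma(M,T,\theta)=|\GL_r(\cO_c)|^{-1}\sum_{x\in M^{m+1}}\chi\big(\tilde\Omega(\tilde Tx_0,x_0,\ldots,\tilde Tx_m,x_m)\big).$$
An element $g\in\GL_r(\cO_c)$ acting on $x$ multiplies these determinants by $(\det g)^2$. So $\Sigma$ is a sum of signs indexed by certain free direct summands $U\subset M$ of rank $r$, which we call \emph{good}. For $n$ even, $U$ is good if $\theta(U)=0$ and $T:U\to M/U$ is bijective. For $n$ odd, $U$ is good if $\tilde T:U\to\tilde M/U$ is bijective.

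\begin{lem}\label{Lsum}
Suppose that $\theta(y)=1$ for some $y\in M$. Give $M'=\ker\theta$ the volume form $\Omega_M(y,\cdot)$, and write $Tx=T'x+\theta'(x)y$ with $T'x\in M'$ for $x\in M'$. Then
$$\Sigma(M,T,\theta)=\begin{cases}\Sigma(M',T',\theta')&\text{if }n=2m,\\ q^{cm}\,\Sigma(M',T',\theta')&\text{if }n=2m+1.\end{cases}$$
\end{lem}

\begin{pf}
For $n$ even, the two sums coincide once $\tilde M'$ is identified with $M$. Let $n$ be odd. Only tuples for which $(\theta(x_i))_i$ is unimodular contribute. Using $\GL_{m+1}(\cO_c)$ we normalize this vector to $(1,0,\ldots,0)$, whose stabilizer has order $q^{cm}|\GL_m(\cO_c)|$. This gives
$$\Sigma(M,T,\theta)=q^{-cm}|\GL_m(\cO_c)|^{-1}\sum_{x_1,\ldots,x_m\in M'}\ \sum_{x_0\in y+M'}\chi(\rho(x_0)),$$
where $\rho=\Omega_M(\cdot,Tx_1,x_1,\ldots,Tx_m,x_m)$.

The inner sum vanishes unless $\rho(M')=0$ and $\rho(y)$ is a unit. In that case $\rho=\rho(y)\theta$, and $\rho(Tx_i)=0$ forces $\theta'(x_i)=0$ for all $i$. Conversely, if all $\theta'(x_i)$ vanish, then $\rho(M')=0$ because $M'$ has rank $2m$. The inner sum is then $q^{2cm}\chi(\Omega_{M'}(T'x_1,x_1,\ldots,T'x_m,x_m))$.
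\end{pf}

\subsection{Orbital integrals as sums over lattices}

By definition, $I(P,\ell)$ is the number of $s$-lattices that contain $v$ and are stable under $\pi^sX$. Call a lattice $L\subset V$ \emph{admissible} if $v\in L$, $v^*L\subset\cO$ and $RL\subset L$. For such an $L$ put
$$\Sigma(L)=\Sigma(L/\varpi^cL,\,T,\,\varpi^sv^*),$$
the volume form being the appropriate element of $\varpi^{\mathbb{Z}}\Omega$.

\begin{lem}\label{Llat}
\begin{enumerate}
\item[(i)] We have $I'(P,\ell)=q^{-d_n}\sum_{L\ \mathrm{admissible}}\Sigma(L)$, where $d_n=c\binom r2+s\binom{r+1}2$.
\item[(ii)] Both $I$ and $I'$ vanish unless $Z$ is integral over $\cO$ and $\ell(R)\subset\cO$. Both are invariant under $\ell\mapsto u\ell$ for $u\in R^\times$.
\item[(iii)] If $n$ is even, both are invariant under $S_t$ for $t\in\cO$.
\end{enumerate}
\end{lem}

\begin{pf}
(i) The orbital integral of the characteristic function of the coset is the integral of $\eta(\Omega(g))$ over the bases $g$ of $V$ in which the triple belongs to the coset. Such a basis spans an admissible lattice $L$, and its first $r$ vectors span a good summand $U$ of $L/\varpi^cL$. The shape of $\xi$ shows that $\eta(\Omega(g))$ is $\eta(-1)^m$ times the sign of $U$.

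Conversely, fix $L$ and $U$. The bases of $L$ giving rise to $U$ have volume $|\GL_r(\cO_c)|/b_n$. On this set the matrix of $T:U\to M/U$, or of $\tilde T:U\to\tilde M/U$, is equidistributed in $\GL_r(\cO_c)$. So the congruence imposed on the lower left block defines a set of volume $b_n^{-1}$. If $s=0$ there is no other condition.

If $s>0$, write $X=\left(\begin{smallmatrix}X_1&X_2\\ \varpi^{-s}B&X_4\end{smallmatrix}\right)$ with $B\in\GL_m(\cO)$. We still need $X_1$, $X_2$ and $X_4$ to be integral. The matrices $\varpi^sX_1^2+X_2B$ and $BX_1+X_4B$ are blocks of $Z$, so it suffices that $X_1$ be integral. A change of basis $\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$, $y\in\gl_m(\cO)$, fixes $B$ and replaces the integral matrix $\varpi^sX_1$ by $\varpi^sX_1-yB$. The volume is therefore $b_n^{-1}q^{-sm^2}$. Multiplying by the constant in $f'_s$ gives (i).

(ii) For $I'$ this follows from (i), because $u\ell$ is represented by $(X,uv,v^*)$ and $\Sigma(L)$ does not involve $v$. Let $\Lambda$ be counted by $I$. It is stable under $R$. For $x\in\Lambda$ and $y=(\pi^sX)^ix$ we have
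$$h(Z^ix,x)=h(y,y)\in\cO,\qquad h(TZ^ix,x)=\bar\pi^sh(\pi^sXy,y)\in\cO_E\cap F=\cO.$$
Hence $h(ax,x)\in\cO$ for all $a\in R$. In particular $\ell(R)\subset\cO$, and $\Lambda$ is also an $s$-lattice for the form $h(u\,\cdot,\cdot)$ when $u\in R^\times$.

(iii) The test functions themselves are invariant under $S_t$.
\end{pf}

\subsection{Two reductions}

Suppose first that $\ell(1)=a\neq0$. Then $V=Fv\oplus V'$ with $V'=\ker v^*$. We define $\lambda\in F$ and a triple $(X',v',v'^*)$ on $V'$ by
\begin{equation}\label{R1}
Xv=\lambda v+v',\qquad Xx=X'x+v'^*(x)v\quad(x\in V').
\end{equation}
Row operations give $\Omega(v,\cdot)=a^n\Omega'$. On the unitary side, the same formulas give a matching regular triple on $W'=v^\perp$, equipped with the form $a^{-1}h$.

Suppose next that $\ell(1)=0$ and $\ell(T)=1$. Then $V=Fv\oplus FTv\oplus V''$ with $V''=\ker v^*\cap\ker v^*T$. Applying $v^*$ and $v^*T$, we find that
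\begin{equation}\label{R2}
Xv=\varpi^{-s}Tv,\qquad X(Tv)=Zv=v''+\alpha v+\beta Tv,\qquad Xx=X''x+v''^*(x)v\quad(x\in V'')
\end{equation}
for a triple $(X'',v'',v''^*)$ on $V''$. Here $v''^*=v^*Z|_{V''}$, $\beta=\ell(Z)$ and $\alpha=\ell(TZ)-\varpi^s\ell(Z)^2$. Row operations give $\Omega(Tv,v,\cdot)\in\varpi^{\mathbb{Z}}\Omega''$. The same formulas give a matching regular triple on $W''=\{v,Xv\}^\perp$, equipped with the form $h$.

\begin{lem}\label{Lind}
Assume Theorem \ref{T1} in ranks less than $n$. Then $I'(P,\ell)=I(P,\ell)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $s=0$ and $\ell(1)\notin\fp$;
\item[(ii)] $n$ is even and $\ell(T)\notin\fp$.
\end{enumerate}
\end{lem}

\begin{pf}
By Lemma \ref{Llat}(ii) we may assume that $Z$ is integral and $\ell(R)\subset\cO$.

(i) Multiplying $\ell$ by a unit, we may assume that $\ell(1)=1$. Then $\lambda=\ell(X)\in\cO$. By \eqref{R1}, the lattices counted by $I$ are the $\cO_Ev\oplus\Lambda'$ with $\Lambda'$ counted in rank $n-1$. Likewise the admissible lattices are the $\cO v\oplus L'$ with $L'$ admissible. Lemma \ref{Lsum} with $y=v$ gives $\Sigma(L)=q^{d_n-d_{n-1}}\Sigma(L')$, and we conclude by induction.

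(ii) If $s=0$, we may assume by (i) that $\ell(1)\in\fp$. Then, for every $s$, the element $1-\ell(1)\ell(T)^{-1}T$ is a unit of $R$. Multiplying $\ell$ by it and by a scalar unit, we reduce to the case $\ell(1)=0$, $\ell(T)=1$. In \eqref{R2} we then have $\alpha,\beta\in\cO$.

A lattice $\Lambda$ counted by $I$ contains $\Lambda_0=\cO_Ev\oplus\cO_E\pi^sXv$. We have
$$h(v,v)=0,\qquad h(\pi^sXv,v)=\bar\pi^{-s},\qquad h(\pi^sXv,\pi^sXv)=\ell(Z).$$
Since $s\leqslant c$, it follows that $\Lambda_0$ is an $s$-lattice of rank two. As $h(\Lambda,\Lambda)\subset\pi^{-s}\cO_E$, it splits off: $\Lambda=\Lambda_0\oplus\Lambda''$ with $\Lambda''$ an $s$-lattice in $W''$. By \eqref{R2}, such a sum is stable under $\pi^sX$ if and only if $v''\in\Lambda''$ and $\pi^sX''\Lambda''\subset\Lambda''$. So the reduction does not change $I$.

On an admissible lattice $L$ the forms $v^*$ and $v^*T$ are integral, so $L=\cO v\oplus\cO Tv\oplus L''$. For $x\in V''$ we have
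$$Tx=T''x+\varpi^sv''^*(x)v,\qquad Zx=Z''x+v''^*(T''x)v+v''^*(x)Tv.$$
Together with \eqref{R2}, this shows that such a sum is admissible if and only if $L''$ is admissible.

Let $M=L/\varpi^cL$. In $M$ we have $\ker(\varpi^sv^*)=\ker(v^*)\oplus\fp^{c-s}Tv$. We claim that $\chi(\Omega_M(Tx_1,x_1,\ldots,Tx_m,x_m))$ does not change when some $x_i$ is replaced by $x_i+bTv$ with $b\in\fp^{c-s}$. Indeed $bT^2=0$ on $M$, so $Tx_i$ is unchanged. By symmetry we may assume that the $x_j$ and $Tx_j$ form a basis. Expanding $v$ in this basis shows that $bTv$ is a combination of the $Tx_j$, which proves the claim.

The claim gives $\Sigma(L)=q^{sm}\Sigma(M,T,v^*)$. We now apply Lemma \ref{Lsum} with $y=Tv$, and then again with $y=v$. We obtain
$$\Sigma(L)=q^{sm+c(m-1)}\Sigma(L'')=q^{d_n-d_{n-2}}\Sigma(L'').$$
So the reduction does not change $I'$ either, and we conclude by induction.
\end{pf}

\section{Weil representations and Fourier transforms}\label{Sweil}

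In this section $c$ is arbitrary. A \emph{test datum} is a family $\mathbf f=(f',(f_W)_W)$ of locally constant, compactly supported functions of the triple $(X,v,v^*)$. It defines a function $\Phi_{\mathbf f}=O(\cdot,f')-O(\cdot,f_W)$ on $\cA_n$. Let $\cD_n$ be the space of all these functions. For $\Phi\in\cD_n$ we write $\Phi_P=\Phi(P,\cdot)$. We put
$$\sn(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\quad \bn(a)=\begin{pmatrix}1&0\\a&1\end{pmatrix},\quad \sd(a)=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},\quad \sw=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$

Fix a character $\psi$ of $F$ of conductor $\cO$. Let $\cF$ be the Fourier transform in $(v,v^*)$ for the pairing $\psi(v_1^*v_2+v_2^*v_1)$ and the self-dual measure. The group $\SL_2(F)$ acts on test data by the Weil representations attached to the quadratic form $v^*v$. The element $\sn(a)$ acts by multiplication by $\psi(av^*v)$. The element $\sw$ acts by $\cF$ on $f'$ and by $\gamma_W\cF$ on $f_W$, where $\gamma_W$ is the Weil index of $x\mapsto\psi(h(x,x))$. We have
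$$\gamma_W=\gamma^n\eta(\det W)$$
for a constant $\gamma$ with $\gamma^2=\eta(-1)$. For these facts, valid in every characteristic, see \cite[Lemma 1.2 and Proposition 1.3]{JL}.

\begin{prop}\label{Pweil}
The action of $\SL_2(F)$ descends to $\cD_n$. If $P$ is separable, then $\Phi\mapsto\Phi_P$ is an $\SL_2(F)$-equivariant map into a space of functions carrying a smooth representation of $\SL_2(A)$, in which
\begin{equation}\label{kir}
(\sn(a)\Phi_P)(\ell)=\psi(\ell(a))\Phi_P(\ell),\qquad(\sd(u)\Phi_P)(\ell)=\eta(\det u)\,|\det u|\,\Phi_P(u^2\ell).
\end{equation}
If $c\geqslant1$, then $\cD_1$ has no nonzero vector fixed by $\SL_2(\cO)$.
\end{prop}

\begin{pf}
Fix a separable $P$, put $A_E=A\otimes_FE$, and write $\ell=\Tr_{A/F}(\zeta\,\cdot)$ with $\zeta\in A^\times$. The operators $X$ with characteristic polynomial $P$ form one closed orbit on the linear side. On the unitary side they form finitely many closed orbits, indexed by the classes $\alpha$ of $A^\times$ modulo norms from $A_E^\times$. Integrating first over these orbits, we get
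\begin{equation}\label{torus}
\Phi_{\mathbf f}(P,\ell)=\int_{A^\times}\varphi'(\zeta/y,y)\,\eta(\det y)\,d^\times y-\int_{u\bar u=1}\varphi_\alpha(ux)\,du,\qquad\zeta=\alpha x\bar x.
\end{equation}
Here $\varphi'\in C_c^\infty(A^2)$ and $\varphi_\alpha\in C_c^\infty(A_E)$ are finite linear combinations of translates of the functions $f'(X,\cdot)$ and $f_W(X,\cdot)$. The formation of $\varphi=(\varphi',(\varphi_\alpha)_\alpha)$ commutes with $\SL_2(F)$.

The $A$-valued quadratic forms $xy$ and $\alpha x\bar x$ define a Weil representation of $\SL_2(A)$ on the space of all such families $\varphi$, by \cite[Proposition 1.3]{JL} applied to each factor of $A$. It extends the action of $\SL_2(F)$, because the Weil index is multiplicative. The element $\sd(u)$ sends $\varphi'$ to $|\det u|\varphi'(u\,\cdot)$ and $\varphi_\alpha$ to $\eta(\det u)|\det u|\varphi_\alpha(u\,\cdot)$. So the right side $J_\varphi(\zeta)$ of \eqref{torus} transforms as in \eqref{kir}. It remains to show that $J_\varphi=0$ implies $J_{g\varphi}=0$ for all $g\in\SL_2(A)$. The descent to $\cD_n$ will then follow from the density of separable $P$.

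The function $J_\varphi$ is integrable on $A$. For some positive constants $C'$ and $C_\alpha$ we have
$$\mu(\varphi):=\int_AJ_\varphi(\zeta)\,d\zeta=C'\iint\varphi'(x,y)\,\eta(\det y)\,dx\,dy-\sum_\alpha C_\alpha\int\varphi_\alpha(x)\,dx.$$
This depends only on the restriction of $\sw\varphi$ to the zero loci of the quadratic forms, so $\mu$ is invariant under $\bn(A)$. Moreover $\mu(\sd(u)\varphi)=\eta(\det u)|\det u|^{-1}\mu(\varphi)$. If $J_\varphi=0$, then $\mu(g\varphi)$ vanishes on the dense cell $\bn(A)\sd(A^\times)\sn(A)$, hence for all $g$. Since $a\mapsto\mu(\sn(a)g\varphi)$ is the Fourier transform of $J_{g\varphi}$, we get $J_{g\varphi}=0$.

Finally, let $n=1$ and $c\geqslant1$, and suppose that $J_\varphi$ is fixed by $\SL_2(\cO)$. Applying $\sd(u)$ for a unit $u$ with $\eta(u)=-1$ gives $\mu(\varphi)=0$. By the Iwasawa decomposition $\mu(g\varphi)=0$ for all $g$, so $J_\varphi=0$.
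\end{pf}

Let $\cG$ be the operator on test data given by the Fourier transform in $X$, for the pairing $\psi(\Tr X_1X_2)$ and the self-dual measure, multiplied on the component $W$ by $\nu_W=\gamma^{n(n-1)/2}\eta(\det W)^{n-1}$. It commutes with $\SL_2(F)$. Up to the sign of $t$, it exchanges composition with $S_t$ and multiplication by $\psi(t\ell(X))$.

\begin{prop}\label{Pfour}
The operator $\cG$ descends to an automorphism of $\cD_n$. For $a\in F^\times$, identify the slice $\{\ell(1)=a\}$ with $\cA_{n-1}\times F$ by \eqref{R1}. Then restriction to the slice maps $\cD_n$ to $\cD_{n-1}\otimes C_c^\infty(F)$, and it transforms $\cG$ into the tensor product of $\sw\cG$ with the Fourier transform in $\lambda$.
\end{prop}

\begin{pf}
On either side, the pairs with $v^*v=a$ form at most one orbit, and it is closed. Integrating first over this orbit turns $\mathbf f$ into a test datum of rank $n-1$ depending on $\lambda$, which computes $\Phi_{\mathbf f}$ on the slice. In the coordinates \eqref{R1} we have
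$$\Tr X_1X_2=\Tr X_1'X_2'+v_1'^*v_2'+v_2'^*v_1'+\lambda_1\lambda_2.$$
Moreover $\det W=a^n\det W'$, so that $\nu_W=\gamma_{W'}\nu_{W'}$. This proves the last assertion at the level of test data. By Proposition \ref{Pweil} and induction from the trivial case $n=0$, if $\Phi_{\mathbf f}=0$ then $\Phi_{\cG\mathbf f}$ vanishes on every slice, hence everywhere. The induced operator is invertible because $\cG$ has finite order.
\end{pf}

\section{Two vanishing criteria}\label{Svan}

Let $n\geqslant1$. We use two facts about $\SL_2$. First,
\begin{equation}\label{cell}
\bn(y)\sn(x)=\sn(x/u)\,\sd(u^{-1})\,\bn(y/u)\qquad\text{if }u=1+xy\text{ is invertible}.
\end{equation}
Second, $\sn(\fp^i)$ and $\bn(\fp^j)$ generate $\SL_2(F)$ when $i+j<0$. A function fixed by $\sn(F)$ vanishes on the dense set $\{\ell(1)\neq0\}$. Hence, as in \cite{BP},
\begin{equation}\label{gen}
\text{if }\Phi\in\cD_n\text{ is fixed by }\sn(\fp^i)\text{ and }\bn(\fp^j)\text{ with }i+j<0,\text{ then }\Phi=0.
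\end{equation}
The support of $\Phi$ is open. So a closed condition holds on the support as soon as it holds at its points with $P$ separable. We will use this without comment.

\begin{lem}\label{LA}
Let $c\geqslant1$. Suppose that $\Phi\in\cD_n$ is fixed by $\SL_2(\cO)$ and by the $S_t$ with $t\in\cO$, and that $\ell(X)\in\cO$ on its support. Then $\Phi=0$.
\end{lem}

\begin{pf}
Call $(P,\ell)$ \emph{integral} if $P\in\cO[z]$ and $\ell(\cO[X])\subset\cO$. Equivalently, some lattice $L$ satisfies $XL\subset L$, $v\in L$ and $v^*L\subset\cO$. We first show that the support of $\Phi$ consists of integral points.

Let $P$ be separable. Then $\Phi_P$ is fixed by $g=\sn(X)\bn(1)$, which has trace $2+X$. Suppose that $X$ is not integral in some field factor $F_1$ of $A$. The component $g_1\in\SL_2(F_1)$ then has two eigenvalues in $F_1$ of different absolute values. The stabilizer of $\Phi_P$ in $\SL_2(F_1)$ is open and normalized by $g_1$. It therefore contains two opposite unipotent subgroups, and so it is the whole group. As $\ell$ is nonzero on $F_1$, invariance under $\sn(F_1)$ gives $\Phi_P=0$.

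Thus $P\in\cO[z]$ on the support. By invariance under $S_1$, the polynomial
$$\det(z-X-vv^*)=P(z)\Big(1-\sum_{i\geqslant0}\ell(X^i)z^{-i-1}\Big)$$
also lies in $\cO[z]$, so all the $\ell(X^i)$ are in $\cO$. The function $\sw\cG\Phi=\cG\Phi$ satisfies the same hypotheses as $\Phi$, so its support is integral too.

We now use induction on $n$, the case $n=1$ being part of Proposition \ref{Pweil}. Fix $a\in\cO^\times$, and let $(\Phi_\lambda)_{\lambda\in F}$, with $\Phi_\lambda\in\cD_{n-1}$, be the restriction of $\Phi$ to the slice $\ell(1)=a$. An integral point of this slice reduces to an integral point of $\cA_{n-1}$. By Proposition \ref{Pfour} and Fourier inversion in $\lambda$, both $\Phi_\lambda$ and $\sw\cG\Phi_\lambda$ have integral support.

In particular both are fixed by $\sn(\cO)$. So $\Phi_\lambda$ is fixed by $\sn(\cO)$ and $\bn(\cO)$, hence by $\SL_2(\cO)$, and $\sw\cG\Phi_\lambda=\cG\Phi_\lambda$. Since $\ell(X)\in\cO$ on the support of $\cG\Phi_\lambda$, the function $\Phi_\lambda$ is fixed by the $S_t$ with $t\in\cO$. By induction $\Phi_\lambda=0$. Thus $\ell(1)\in\fp$ on the support of $\Phi$, and \eqref{gen} applies.
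\end{pf}

\begin{lem}\label{LB}
Let $c\geqslant2$, $j\geqslant0$ and $\Phi\in\cD_n$. Suppose that:
\begin{enumerate}
\item[(a)] on the support of $\Phi$ we have $P\in\cO[z]$ and $\ell(\cO[X])\subset\fp^j$;
\item[(b)] $\Phi$ is invariant under $\ell\mapsto u\ell$ for $u\in\cO[X]^\times$, and under $S_t$ for $t\in\fp^{c-1-j}$;
\item[(c)] $\Phi_P$ is fixed by $\bn(\varpi^j\cO[X])$ for every separable $P$.
\end{enumerate}
Then $\Phi=0$.
\end{lem}

\begin{pf}
Let $p(z)=1+z-z^{q^{n!}}$. If $P\in\cO[z]$, the roots of $P$ modulo $\fp$ lie in the field with $q^{n!}$ elements. So $u=p(X)$ and $p'(X)$ are units of $\cO[X]$. By (a), (c) and \eqref{cell} with $x=\varpi^{-j}$ and $y=\varpi^j(u-1)$, the element $\sd(u)$ fixes $\Phi_P$. By \eqref{kir} and (b), it follows that $\eta(\det p(X))=1$ on the support of $\Phi$.

Take a point of the support and $t\in\fp^{c-1-j}$. In the basis $(X^iv)_i$, the matrix of $X$ is integral and that of $tvv^*$ is divisible by $\varpi^{c-1}$. Hence
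$$\det p(X+tvv^*)\equiv\det p(X)\,\big(1+t\,\ell(p'(X)/p(X))\big)\pmod{\fp^{2c-2}}.$$
We have $2c-2\geqslant c$, and the support is stable under $S_t$. So $\eta$ is trivial on the last factor for every such $t$. This forces $\ell(p'(X)/p(X))\in\fp^{j+1}$ on the support. By (b) we get $\ell(1)\in\fp^{j+1}$ there. So $\Phi$ is fixed by $\sn(\fp^{-j-1})$ and $\bn(\fp^j)$, and \eqref{gen} applies.
\end{pf}

\section{End of the proof of Theorem \ref{T1}}\label{Send}

Let $\Phi=I'-I\in\cD_n$, and assume the theorem in lower ranks.

Suppose first that $s=0$. Then $f'_0$ is invariant under translation of $(v,v^*)$ by $\cO^n\times(\fp^c)^n$, and $\cF\one_\Lambda$ is supported on $\pi^{-c}\Lambda$. So $\ell(1)\in\fp^{-c}$ on the support of $\sw\Phi$. Together with Lemma \ref{Lind}(i), this gives
\begin{equation}\label{level}
\Phi\text{ is fixed by }\sn(\fp^{-1})\text{ and }\bn(\fp^c)\qquad(s=0).
\end{equation}
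This also holds for $c=0$. In that case $I'$ is the sum of $\eta(\Omega(L))$ over the admissible lattices, and the proof of Lemma \ref{Lind}(i) applies without any character sum. Then \eqref{gen} gives $\Phi=0$, which is the proof of \cite{BP}. From now on $c\geqslant1$.

\subsection{Odd rank}\label{Sodd}

Choose a unit $u\in1+\fp^{c-1}$ with $\eta(u)=-1$. By \eqref{level} and \eqref{cell}, $\Phi$ is fixed by $\sd(u)$. But $\Phi$ is invariant under $\ell\mapsto u^2\ell$, so \eqref{kir} gives $\sd(u)\Phi=\eta(u)^n\Phi=-\Phi$. Hence $\Phi=0$.

\subsection{Even rank}

Let $n=2m$ and $e=c-s$. We first prove the functional equation
\begin{equation}\label{AL}
(\sw\Phi)(P,\ell)=q^{-em}\,\eta\big((-1)^m\Delta\big)\,\Phi(P,\varpi^e\ell).
\end{equation}
On the unitary side, an $s$-lattice satisfies $\cF\one_\Lambda=q^{-em}\one_{\pi^{-e}\Lambda}$, and $\gamma_W=\eta((-1)^m\Delta)$. On the linear side, $f'_s$ is the product of a function of $X$ with the characteristic function of $\{v\in\cO^n,\ v^*\in(\fp^e)^m\times\cO^m\}$. The function of $X$ is invariant under $X\mapsto w_0\,{}^tXw_0$, where $w_0$ is the antidiagonal permutation matrix. Hence
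$$\cF f'_s(X,v,v^*)=q^{-em}f'_s\big(w_0\,{}^tXw_0,\ w_0\,{}^tv^*,\ \varpi^e\,{}^tv\,w_0\big).$$
Since $\det w_0=(-1)^m$, equation \eqref{AL} follows from \eqref{transp}. In particular,
\begin{equation}\label{dual}
\text{if }\sn(a)\text{ fixes }\Phi_P,\text{ then so does }\bn(\varpi^ea)\qquad(a\in A,\ P\text{ separable}).
\end{equation}

Suppose that $\Phi\neq0$, and let $j\geqslant0$ be the least valuation of $\ell(1)$ on its support. By Lemmas \ref{Llat}(ii) and \ref{Lind}(ii), on the support we have
\begin{equation}\label{supp}
\ell(u)\in\fp^j,\qquad\ell(Tu)\in\fp\qquad(u\in R^\times).
\end{equation}
By \eqref{dual}, $\Phi$ is fixed by $\sn(\fp^{-j})$ and $\bn(\fp^{e-j})$. So \eqref{gen} gives
$$2j\leqslant e.$$
If $s=0$, we also have $j\geqslant1$ by Lemma \ref{Lind}(i), which excludes $(c,s)=(1,0)$. If $s=c$, then $j=0$ and $\Phi$ is fixed by $\SL_2(\cO)$. We reach a contradiction in each of the four remaining cases.

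\medskip\noindent\emph{Case 1: $c\geqslant2$, $s<c$ and $(c,s)\neq(2,0)$.} Put $i=c-1-j$. The inequality $2j\leqslant e$ gives $i\geqslant\max(s,1)$, so $u=1+\varpi^iX$ is a unit of $R$ on the support. Put $x=\varpi^{-j}$ and $y=\varpi^{e-1}T$, so that $u=1+xy$. By \eqref{supp} and \eqref{dual}, the four unipotent matrices in \eqref{cell} fix $\Phi_P$. Hence so does $\sd(u)$. By \eqref{kir} and Lemma \ref{Llat}(ii),
$$\eta\big(\det(1+\varpi^iX)\big)=1\quad\text{on the support of }\Phi.$$
The support is stable under $S_t$ for $t\in\cO$, and
$$\det\big(1+\varpi^i(X+tvv^*)\big)=\det(u)\,\big(1+t\varpi^i\ell(u^{-1})\big).$$
By invariance under $R^\times$, the support contains a point where $\ell(u^{-1})$ has valuation exactly $j$. At this point we find that $\eta$ is trivial on $1+\fp^{i+j}=1+\fp^{c-1}$, which is false.

\medskip\noindent\emph{Case 2: $(c,s)=(2,0)$.} Here $j=1$ and $R=\cO[X]$. The additive group of $R$ is generated by $R^\times$ and $X$. Indeed, differences of units give the radical of $R$ and, modulo the radical, every residue field other than $\mathbb{F}_2$. There are at most two residue fields equal to $\mathbb{F}_2$, and $X$ separates them. So \eqref{supp} gives $\ell(R)\subset\fp$ on the support. By \eqref{dual} and Lemma \ref{Llat}, Lemma \ref{LB} applies with $j=1$ and gives $\Phi=0$.

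\medskip\noindent\emph{Case 3: $s=c=1$.} By \eqref{supp} we have $\ell(X)\in\cO$ on the support. Lemmas \ref{Llat}(iii) and \ref{LA} give $\Phi=0$.

\medskip\noindent\emph{Case 4: $s=c\geqslant2$.} We check that Lemma \ref{LB} applies to $\cG\Phi$ with $j=0$. By \eqref{supp} we have $\ell(X)\in\fp^{1-c}$ on the support of $\Phi$. So $\cG\Phi$ is invariant under $S_t$ for $t\in\fp^{c-1}$.

The function $\cG f'_c$ is the product of $\one_{\cO^n}(v)\one_{\cO^n}(v^*)$ with a function supported on $\gl_n(\cO)$. Its orbital integrals therefore satisfy (a) and are invariant under $\cO[X]^\times$.

On the unitary side, the lattice $\{X\mid X\Lambda^\#\subset\Lambda\}$ is spanned by the operators $xx^*$ with $x\in\Lambda$. Its dual is thus $\{X\mid h(Xx,x)\in\cO\text{ for all }x\in\Lambda\}$. Its volume depends only on the valuation of the Gram determinant of $\Lambda$. Also, $c$-lattices are self-dual for $\Tr_{E/F}h$ and integral for $h(x,x)$, so they exist only in the space with $\gamma_W=1$. The unitary term of $\cG\Phi$ is therefore a constant times the number of $c$-lattices $\Lambda\ni v$ on which $h(Xx,x)$ is integral. Such a lattice satisfies $X\Lambda\subset\pi^{-c}\Lambda^\#=\Lambda$, and so $h(ax,x)\in\cO$ for all $a\in\cO[X]$ and $x\in\Lambda$. As in Lemma \ref{Llat}(ii), this term also satisfies (a) and is invariant under $\cO[X]^\times$.

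Finally, (c) follows from (a) because $\cG\Phi$ is fixed by $\sw$. So $\cG\Phi=0$, and hence $\Phi=0$. This completes the proof of Theorem \ref{T1}.

\section{Vertex lattices: proof of Theorem \ref{T2}}\label{Svertex}

Here $c=1$. We use $T$, $Z$, $R$ and \eqref{R2} with $s=1$. Let $\Phi_{n,k}\in\cD_n$ be the difference of the two orbital integrals. Then
$$\Phi_{n,k}(P,\ell)=\sum_{L_\bullet\ \mathrm{adapted}}\epsilon(L_\bullet)-\#\{\Lambda\mid\pi X\Lambda\subset\Lambda,\ v\in\Lambda^\#\}.$$
The chains and the vertex lattices have type $k$, and $\epsilon(L_\bullet)$ is computed with $\Omega$ in place of $\det$. Both terms are taken to be zero if $k\notin[0,m]$. We show that $\Phi_{n,k}=0$ by induction on $n$, the case $n=0$ being trivial. Both terms vanish unless $\ell(1)\in\cO$, and both are invariant under $\ell\mapsto u\ell$ for $u\in\cO^\times$.

\begin{lem}\label{LV1}
We have $\ell(1)\in\fp$ on the support of $\Phi_{n,k}$.
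\end{lem}

\begin{pf}
It suffices to prove the vanishing when $\ell(1)=1$. We use \eqref{R1}. Both terms vanish unless $\lambda\in\cO$, which we assume. The lattices counted are the $\cO_Ev\oplus\Lambda'$, where $\Lambda'$ is a vertex lattice of type $k$ with $\pi X'\Lambda'\subset\Lambda'$ and $\pi v'\in\Lambda'^\#$.

An adapted chain satisfies $L_i=\cO v\oplus(L_i\cap V')$ for $0\leqslant i\leqslant3$. The lattices $L'_i=L_{i+2}\cap V'$ form a chain of type $k$ in $V'$. We have $G_i=G'_{i-2}$ for $i\not\equiv0\pmod 4$, while $G_0=\langle v\rangle\oplus G'_{-2}$. The conditions $XL_i\subset L_{i+2}$ become
$$X'L'_i\subset L'_{i+2},\qquad v'\in L'_0,\qquad\varpi v'^*L'_3\subset\cO.$$

If $n$ is even, the maps $G_2\to G_4$ and $G_3\to G_5$ become
$$(\varpi v'^*,X'):G'_0\to\langle\varpi^{-1}v\rangle\oplus G'_2\qquad\text{and}\qquad X':G'_1\to G'_3.$$
For $x_1,\ldots,x_m$ we take the vectors $x'_0,\ldots,x'_{m-1}$ attached to $L'_\bullet$. Then
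$$\epsilon(L_\bullet)=\eta\big(\Omega(v,x'_0,X'x'_1,x'_1,\ldots)\big)=\epsilon(L'_\bullet).$$
If $n$ is odd, the bijectivity conditions become those for $X':G'_{-2}\to G'_0$ and $X':G'_{-1}\to G'_1$. Taking $x_0=v$ shows again that the signs agree.

So $\Phi_{n,k}(P,\ell)=\Phi_{n-1,k}(P',\varpi\ell')=0$.
\end{pf}

The transform $\cF$ sends the characteristic function of $\{v\in L_0,\ v^*L_3\subset\cO\}$ to $q^{-m-k}$ times that of $\{v\in L_3,\ v^*L_0\subset\cO\}$. It sends $\one_{\Lambda^\#}$ to $q^{-n/2-k}\one_{\pi^{-1}\Lambda}$. So $\ell(1)\in\fp^{-1}$ on the support of $\sw\Phi_{n,k}$. With Lemma \ref{LV1}, this shows that $\Phi_{n,k}$ is fixed by $\sn(\fp^{-1})$ and $\bn(\fp)$. If $n$ is odd, we conclude as in \S\ref{Sodd}.

Let $n=2m$, and define $\Psi_{n,k}\in\cD_n$ by $\Psi_{n,k}(P,\ell)=q^{m+k}(\sw\Phi_{n,k})(P,\varpi^{-1}\ell)$. Then
$$\Psi_{n,k}(P,\ell)=\sum_{L_\bullet}\epsilon(L_\bullet)-\gamma_W\,\#\{\Lambda\mid\pi X\Lambda\subset\Lambda,\ v\in\Lambda\},$$
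where the chains satisfy the same conditions with respect to $X$, but now $v\in L_3$ and $v^*L_4\subset\cO$. Both terms vanish unless $Z$ is integral and $\ell(R)\subset\cO$.

The same Fourier computation, with $\gamma_W^2=1$, gives $(\sw\Psi_{n,k})(P,\ell)=q^{k-m}\Phi_{n,k}(P,\varpi\ell)$. By Lemma \ref{LV1}, $\ell(1)$ is integral on the supports of both $\Psi_{n,k}$ and $\sw\Psi_{n,k}$. Hence $\Psi_{n,k}$ is fixed by $\SL_2(\cO)$.

It is also fixed by $S_t$ for $t\in\cO$. Indeed $\pi vv^*$ preserves $\Lambda$. Moreover $vv^*L_4\subset L_3$, so $vv^*$ maps each $L_i$ into $L_{i+2}$ and induces the zero maps $G_2\to G_4$ and $G_3\to G_5$. By Lemma \ref{LA}, the next lemma therefore gives $\Psi_{n,k}=0$ and finishes the proof of Theorem \ref{T2}.

\begin{lem}
We have $\ell(X)\in\cO$ on the support of $\Psi_{n,k}$.
\end{lem}

\begin{pf}
We may assume that $Z$ is integral, that $\ell(R)\subset\cO$ and that $\ell(T)$ is a unit. Let $u\in\cO^\times+\cO T$. Then $u$ preserves all the lattices involved, and $\eta(\det u)=1$ because $n$ is even. So both terms are invariant under $\ell\mapsto u\ell$. As in Lemma \ref{Lind}(ii), we reduce to the case $\ell(1)=0$, $\ell(T)=1$.

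On the unitary side, the lattice $\cO_Ev\oplus\cO_E\pi Xv$ splits off as in that lemma. Its complement runs over the vertex lattices of type $k-1$ in $W''$ that contain $v''$ and are stable under $\pi X''$. The plane removed is hyperbolic, so $\gamma_W=\gamma_{W''}$.

On the linear side we have $v\in L_3$, $Tv\in L_1$, $v^*L_4\subset\cO$ and $v^*TL_6\subset\cO$. It follows that
$$L_i=\fp v\oplus\cO Tv\oplus L''_i\quad(i=1,2),\qquad L_i=\cO v\oplus\cO Tv\oplus L''_i\quad(i=3,4),$$
for a chain $L''_\bullet$ of type $k-1$ in $V''$. By \eqref{R2}, the conditions $XL_i\subset L_{i+2}$ become
$$X''L''_i\subset L''_{i+2},\qquad v''\in L''_3,\qquad v''^*L''_4\subset\cO.$$
The map $G_2\to G_4$ is induced by $X''$. The map $G_3\to G_5$ is the direct sum of $\langle v\rangle\to\langle Xv\rangle$ and of the map induced by $X''$. Taking $x_1=v$ gives $\epsilon(L_\bullet)=\epsilon(L''_\bullet)$. So $\Psi_{n,k}(P,\ell)=\Psi_{n-2,k-1}(P'',\ell'')$, which is zero by induction.
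\end{pf}

\end{document}
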